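\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ptime}{\textsc{Ptime}}
\newcommand{\rel}[1]{\mathsf{#1}}

\title{Choiceless Polynomial Time does not capture\\ polynomial time on rigid structures}
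\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choiceless Polynomial Time with counting (CPT) has recently been separated from polynomial time. Lower bounds for this logic have relied on inputs with many automorphisms, because a program that constructs an object must construct its whole orbit. On rigid inputs this constraint disappears.

We prove that CPT fails to capture polynomial time even on rigid graphs. The separating query is the solvability of a linear equation system over $\F_2$. On our instances of size $N$, every choiceless program for it builds a structure of size $2^{\Omega((\log N)^{3/2})}$, regardless of its running time. It follows that CPT cannot define a linear order on rigid graphs, and that it can neither recognise rigid graphs nor decide their isomorphism problem. The proof replaces the automorphism group by a system of groupoids of local isomorphisms, for which we establish a support theorem.
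\end{abstract}

\section{Introduction}

It is a long-standing problem whether some logic expresses exactly the polynomial-time properties of unordered finite structures \cite{CH,Gur}. Blass, Gurevich and Shelah \cite{BGS99} approached it through \emph{Choiceless Polynomial Time}, a machine model that may build arbitrary auxiliary objects but may never pick one element from a set. We always include counting and call the resulting logic CPT. In September 2026, OpenAI \cite{OAI1} showed that CPT does not capture \ptime.

The usual explanation of the limits of CPT is symmetry. Whatever a program constructs is closed under the automorphisms of its input, so objects with large orbits are out of reach. This is the basis of the lower bounds of Dawar, Richerby and Rossman \cite{DRR} and of Rossman \cite{Ros}. Pago \cite{Pago} develops it into a lower bound strategy for highly symmetric Cai-F\"urer-Immerman (CFI) graphs. The instances in \cite{OAI1} are highly symmetric as well.

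Is symmetry the \emph{only} obstruction? The test case is that of \emph{rigid} structures, which have no automorphism other than the identity. On a rigid structure every object is an orbit by itself, including every linear order. If CPT could define one of these orders, it would capture \ptime\ on rigid structures by the Immerman-Vardi theorem \cite{Imm,Var}.

For fixed-point logic with counting, Gurevich and Shelah \cite{GS} ruled this out with their \emph{multipedes}. Blass, Gurevich and Shelah \cite{BGS02} then proposed multipedes as a challenge for CPT, but CPT turned out to capture \ptime\ on them \cite{AGGP}. To the best of our knowledge, no polynomial-time query was known to be undefinable in CPT on rigid structures. We give such a query.

\paragraph*{Results}

\begin{theorem}[Main Theorem]\label{thm:main}
There is a polynomial-time decidable property of graphs with which no CPT-sentence agrees on all rigid graphs.
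\end{theorem}

The lower bound behind this theorem is quantitative and non-uniform. We state it for iterated interpretations, which characterise CPT (see Section~\ref{sec:prelim}). Here $\cC^q$ is infinitary counting logic with $q$ variables. The query $Q$ asks whether a linear system over $\F_2$, read off from a structure of a fixed vocabulary $\tau$, has a solution.

\begin{theorem}\label{thm:quant}
For all large enough $n$ there are rigid $\tau$-structures $\fA_0\in Q$ and $\fA_1\notin Q$ of the same size $N=2^{\Theta(n^2)}$ with the following property. Let $q\le n/8$, and apply any finite sequence of $\cC^q$-interpretations to both structures. If all structures obtained from $\fA_0$ along the way have at most $2^{n^3/(3200q)}$ elements, then the two final structures have the same size and satisfy the same $\cC^q$-sentences.
\end{theorem}

Thus every interpretation program that decides $Q$ on rigid structures builds a structure of size $2^{\Omega((\log N)^{3/2})}$ on input $\fA_0$. We also obtain three consequences for graph isomorphism and canonisation.

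\begin{corollary}\label{cor:main}
\begin{enumerate}[(a)]
\item No CPT-formula defines a linear order on every rigid graph.
\item The class of rigid graphs is not CPT-definable.
\item No CPT-sentence decides, given the disjoint union of two connected rigid graphs, whether they are isomorphic.
\end{enumerate}
\end{corollary}

Polynomial-time Deep Weisfeiler Leman algorithms decide exactly the CPT-definable properties \cite{GSW}. By (c), these combinatorial isomorphism tests fail already on rigid graphs.

Our structures encode an equation system for $n$ unknown functions $f_1,\dots,f_n$ on $W^n$, where $W$ is a binary vector space of dimension $\Theta(n)$. The function $f_t$ must have low degree in its $t$-th argument, and at every point the $n$ function values satisfy one linear equation. For generic coefficients, the homogeneous system has only the zero solution. This is the source of rigidity. Locally, however, there are many solutions. If a single argument $t$ is confined to a suitable subspace of $W$, then $f_t$ can compensate for changes in all the other functions. To exploit rigidity, a program must therefore leave such subspaces in all $n$ arguments at once. Our support theorem shows that this costs a factor of $2^{\Omega(n^2)}$ per argument, whereas the entire input has size $2^{O(n^2)}$.

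\paragraph*{Related work}
The encoding of equations by pairs of ``feet'' comes from CFI-graphs \cite{CFI} and multipedes \cite{GS}. In contrast to those of \cite{GS}, our segments are unordered. Combining a bound on supports with equivalence in counting logic is the method of \cite{BGS99,DRR}. Shelah \cite{She} already replaced automorphisms by systems of partial automorphisms in this method. His zero-one law (see also \cite{BG}) gives lower bounds on random graphs, and hence on rigid graphs, for the logic \emph{without} counting. Section~\ref{sec:transfer} is in the spirit of these works. Linear groups were first used for CPT lower bounds by Rossman \cite{Ros}.

CPT has also been extended by witnessed symmetric choice \cite{LS}. This extension is strictly stronger than CPT \cite{OAI2}, and it falls short of \ptime\ even in combination with rank operators \cite{Lean}. Symmetric choice selects from orbits, so on our instances it has only singletons to select from. Rank operators, on the other hand, can express $Q$. Our proof is independent of \cite{OAI1,OAI2,Lean}. From the CPT literature it needs only Theorem~\ref{thm:pil} below.

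\section{Preliminaries}\label{sec:prelim}

All structures are finite and relational, and graphs are simple and undirected. We write $[n]=\{1,\dots,n\}$. Logarithms are binary.

\paragraph*{Counting logic and interpretations}
The logic $\cC^q$ has $q$ variables, negation, arbitrary conjunctions and the quantifiers $\exists^{\ge c}$ for $c\in\mathbb N$. A \emph{$\cC^q$-interpretation} $I$ of dimension $d$ consists of $\cC^q$-formulas $\delta(\bar x)$ and $\varepsilon(\bar x,\bar x')$, and a $\cC^q$-formula $\varphi_P(\bar x_1,\dots,\bar x_a)$ for each $a$-ary symbol $P$ of the target vocabulary. All displayed tuples have length $d$ and count towards the $q$ variables, so $2d\le q$ and $ad\le q$. The elements of $I(\fB)$ are the $\varepsilon$-classes of the $d$-tuples that satisfy $\delta$, and $\varphi_P$ defines the relation $P$.

We require that $\varepsilon$ defines an equivalence relation which is respected by the formulas $\varphi_P$. Taking closures achieves this at the cost of a constant factor in $q$.

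\paragraph*{Choiceless Polynomial Time}
An \emph{interpretation program} consists of interpretations $I_{\rm init}$, $I_{\rm step}$ and sentences $\varphi_{\rm halt}$, $\varphi_{\rm out}$. They are written in first-order logic with the H\"artig quantifier, which says that two definable sets have the same size. On input $\fA$, the first stage is $I_{\rm init}(\fA)$, and each further stage arises by applying $I_{\rm step}$. The run ends at the first stage satisfying $\varphi_{\rm halt}$, and it accepts if that stage satisfies $\varphi_{\rm out}$. A \emph{polynomial-time} program comes with a polynomial $p$, and it rejects as soon as the number of stages or the size of a stage exceeds $p(|\fA|)$.

\begin{theorem}[Gr\"adel, Kaiser, Pakusa and Schalth\"ofer \cite{GKPS}]\label{thm:pil}
A property of finite structures is CPT-definable if and only if it is decided by a polynomial-time interpretation program.
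\end{theorem}

The H\"artig quantifier is an infinite disjunction of counting statements. So for every program there is a $q$ such that all its formulas can be written in $\cC^q$.

\paragraph*{Polynomials}
After a choice of coordinates, every function from $\F_2^k$ to $\F_2$ or $\F_4$ is a unique linear combination of square-free monomials. Its \emph{degree} is invariant under affine changes of coordinates. We use two standard facts about Reed-Muller codes \cite[Chapter~13]{MS}. Firstly, $f$ has degree at most $d$ if and only if
\[
\sum_{I\subseteq\{0,\dots,d\}} f\Big(x+\sum_{i\in I}y_i\Big)=0\qquad\text{for all }x,y_0,\dots,y_d .
\]
Secondly, a non-zero function of degree at most $d\le k$ is non-zero at $2^{k-d}$ points or more. Linear maps act on functions by $(gf)(x)=f(g^{-1}x)$. Subspaces, dimensions and tensor products are taken over $\F_2$.

\section{Unordered multipedes over vector spaces}\label{sec:structures}

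From now on, $n\ge 30$ is large enough for all estimates. Let
\[
V=\F_2^{6n},\qquad Z=\F_2^{20n},\qquad W=V\oplus Z,
\]
and let $\pi\colon W\to Z$ be the projection. We apply $\pi$ to tuples componentwise. The sets $\pi^{-1}(z)$ are the \emph{fibres}. Our structures will name the elements of $Z$, but will put no order on the fibres. Accordingly, let
\[
G_1=\{g\in\mathrm{GL}(W)\mid \pi g=\pi\},\qquad G=G_1^n .
\]
The group $G$ acts componentwise on $W^n$.

Let $\cF$ be the space of functions $W\to\F_2$ that have degree at most $n$ on every fibre. Let $\cD\le\cF$ consist of those which also have degree at most $2n$ on $W$. Both spaces are $G_1$-invariant. An \emph{adapted coordinate system} of $W$ is the union of a basis of $V^*$ and a basis of $Z^*$. In any such system, $\cF$ is spanned by the monomials with at most $n$ $V$-coordinates, and $\cD$ is spanned by those among them that have degree at most $2n$.

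We view the following as spaces of functions $W^n\to\F_4$:
\[
\cP=\F_4\otimes\cF^{\otimes n},\qquad
\cP_t=\F_4\otimes\cF^{\otimes(t-1)}\otimes\cD\otimes\cF^{\otimes(n-t)}\quad(t\in[n]).
\]
The members of $\cP_t\le\cP$ have degree at most $2n$ in their $t$-th argument. Since $\cF$ is defined fibre by fibre, $\cP$ is closed under multiplication by arbitrary $\F_4$-valued functions of $\pi x$.

\subsection{The equation system}

Let $\Delta=\{(z,\dots,z)\mid z\in Z\}$ be the diagonal of $Z^n$. Fix a point $z^*\in Z^n\setminus\Delta$ and put $\Omega=\Delta\cup\{z^*\}$.

\begin{lemma}\label{lem:kernel}
There are functions $\alpha_1,\dots,\alpha_n\colon Z^n\to\F_4\setminus\{0\}$ with the following property. Let $f_1,\dots,f_n\colon W^n\to\F_4$ be such that each $f_t$ has degree at most $2n$ in its $t$-th argument, and
\[
\sum_{t}\alpha_t(\pi x)f_t(x)=0\qquad\text{whenever }\pi x\notin\Omega .
\]
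Then $f_1=\dots=f_n=0$.
\end{lemma}

\begin{proof}
For any choice of the $\alpha_t$, the tuples $(f_1,\dots,f_n)$ in question form an $\F_2$-space on which the $2$-group $V^n$ acts by translation. If this space is non-zero, then it contains a non-zero fixed vector, that is, a tuple that depends only on $\pi x$. It therefore suffices to exclude non-zero tuples $\theta=(\theta_1,\dots,\theta_n)$ of functions on $Z^n$ that satisfy the degree bounds and $\sum_t\alpha_t\theta_t=0$ outside $\Omega$.

Choose all values $\alpha_t(z)$ independently and uniformly. A \emph{$t$-line} is a subset of $Z^n$ on which only the $t$-th argument varies. Call it \emph{active} for $\theta$ if $\theta_t$ does not vanish on it. There are at most $n2^{20n^2}$ lines. The number of monomials of degree at most $2n$ on $Z$ is at most $(10e)^{2n}\le 2^{10n}$. Hence the number of tuples $\theta$ that obey the degree bounds and have exactly $L\ge1$ active lines is at most
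\[
\big(n2^{20n^2}\cdot4^{2^{10n}}\big)^L\le 2^{L2^{11n}} .
\]

Fix such a $\theta$. An active $t$-line has at least $2^{18n}$ points with $\theta_t\neq0$, and at most two of them lie in $\Omega$. Every point lies on $n$ lines. So at least $L(2^{18n}-2)/n\ge L2^{17n}$ points outside $\Omega$ have some $\theta_t\ne0$. At each of them the equation holds with probability at most $1/3$, independently. The probability that some non-zero $\theta$ satisfies all equations is thus at most $\sum_{L\ge1}2^{L(2^{11n}-2^{17n})}<1$.
\end{proof}

Fix such functions. We abbreviate $\alpha_t\circ\pi$ to $\alpha_t$, and note that it is $G$-invariant. For $y\in W$, let $y^{(t)}\in W^n$ have entry $y$ at position $t$ and $0$ elsewhere.

For $b\in\cP$, the system $\cL(b)$ has an unknown $f_t(x)\in\F_4$ for all $t\in[n]$ and $x\in W^n$. It consists of the \emph{degree equations}
\[
\sum_{I\subseteq\{0,\dots,2n\}}f_t\Big(x+\sum_{i\in I}y_i^{(t)}\Big)=0
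\qquad(t\in[n],\ x\in W^n,\ y_0,\dots,y_{2n}\in W)
\]
and the \emph{linking equations}
\[
\sum_t\alpha_t(x)f_t(x)=b(x)\qquad(x\in W^n).
\]
The linking equations with $\pi x\in\Delta$ are called \emph{spare}. They will not be part of the query. Their purpose is to hold a right-hand side that breaks all symmetries in $G$.

\begin{lemma}\label{lem:rhs}
There is a $b_0\in\cP$ such that $b_0(x)=0$ whenever $\pi x\notin\Delta$, and $gb_0\ne b_0$ for all $g\in G\setminus\{1\}$.
\end{lemma}

\begin{proof}
Let $A_z\le\cF$ be the space of functions that are affine on $\pi^{-1}(z)$ and zero elsewhere. It has dimension $6n+1$. Choose $b_0$ uniformly from $\bigoplus_{z\in Z}A_z^{\otimes n}$.

Let $g\ne1$, say $g_1\neq 1$. Then $g_1$ moves a point of some fibre $\pi^{-1}(z)$, so $g_1a\ne a$ for some $a\in A_z$. Being distinct and non-zero, $a$ and $g_1a$ are linearly independent over $\F_2$. Therefore $g-1$ is injective on $a\otimes A_z^{\otimes(n-1)}$, and $g$ fixes $b_0$ with probability at most $2^{-(6n+1)^{n-1}}$. As $|G|\le2^{n(26n)^2}$, a union bound completes the proof.
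\end{proof}

Fix such a $b_0$, and let $b_1\in\cP$ be the sum of $b_0$ and the indicator function of $\pi^{-1}(z^*)$.

\subsection{The structures}

Choose a basis of $\F_4$ over $\F_2$. Each unknown then splits into two \emph{bits}, and each equation splits into two equations over $\F_2$. We write such an equation $e$ as $\xi_1+\dots+\xi_l=c$, where $\xi_1,\dots,\xi_l$ is a non-empty list of bits, possibly with repetitions. In a degree equation, the list follows a fixed order of the sets $I$. In a linking equation, it is ordered by $t$ and the bit position.

The \emph{segments} are the bits and the pairs $(e,j)$ with $0\le j\le l$. Each segment $\sigma$ carries the following data.
\begin{itemize}
\item A \emph{linear form} $\ell_\sigma$ on assignments $f=(f_1,\dots,f_n)$. For a bit, this is its value. For $(e,j)$, it is the value of $\xi_1+\dots+\xi_j$.
\item An \emph{address}, which is a tuple over $[n]\times W$. If $\sigma$ comes from an unknown or an equation with index $x$, then the address begins with $(1,x_1),\dots,(n,x_n)$. For a degree equation it continues with $(t,y_0),\dots,(t,y_{2n})$.
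\item A \emph{label}. It records the kind of $\sigma$, its numerical indices ($t$, $j$ and the bit position, where applicable), and the images under $\pi$ of the vectors in its address.
\end{itemize}
A segment is determined by its label and its address. The group $G$ acts on $[n]\times W$ by $g(t,w)=(t,g_tw)$. It thereby acts on addresses, segments and equations. This action preserves labels, maps the list of $e$ to the list of $ge$, and satisfies $\ell_{g\sigma}(gf)=\ell_\sigma(f)$.

\begin{definition}\label{def:structure}
The universe of $\fA(b)$ consists of the \emph{vectors} $(t,w)\in[n]\times W$, the \emph{numerals} $1,\dots,3n+1$, and two \emph{feet} $(\sigma,0),(\sigma,1)$ for every segment $\sigma$. Its vocabulary $\tau$ has the following relations.
\begin{itemize}
\item A total preorder $\preceq$, independent of $b$. Its classes are the sets $\{t\}\times\pi^{-1}(z)$, the single numerals, and for each label the set of all feet of segments with that label.
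\item $\rel{Add}$ contains the triples $((t,w),(t,w'),(t,w+w'))$.
\item $\rel{Addr}$ contains $((\sigma,a),i,v)$ if $v$ is the $i$-th entry of the address of $\sigma$.
\item $\rel{Mate}$ relates the two feet of each segment.
\item $\rel{Sum}$ contains $\big(((e,j-1),a),\,(\xi_j,a'),\,((e,j),a+a')\big)$ for every equation $e$ as above, every $j\in[l]$ and all $a,a'\in\F_2$.
\item Unary relations $\rel{Mark}$ and $\rel{Spare}$. For every equation $e$, the foot $((e,0),0)$ is in $\rel{Mark}$. The foot $((e,l),c)$ is in $\rel{Spare}$ if $e$ is spare, and in $\rel{Mark}$ otherwise.
\end{itemize}
\end{definition}

The size $N$ of $\fA(b)$ does not depend on $b$. It lies between $|W|^n$ and $2^{O(n)}|W|^{3n+1}$, so $N=2^{\Theta(n^2)}$.

With an arbitrary $\tau$-structure we associate a linear system over $\F_2$. It has an unknown $Y_p$ for every element $p$, and the equations
\begin{align*}
Y_p+Y_{p'}&=1&&\text{for }(p,p')\in\rel{Mate},\\
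Y_p+Y_{p'}+Y_{p''}&=1&&\text{for }(p,p',p'')\in\rel{Sum},\\
Y_p&=1&&\text{for }p\in\rel{Mark}.
\end{align*}
Let $Q$ be the class of $\tau$-structures for which this system is solvable. It is closed under isomorphism, and Gaussian elimination decides it in polynomial time.

\begin{proposition}\label{prop:rigid}
We have $\fA(b_0)\in Q$ and $\fA(b_1)\notin Q$, and both structures are rigid.
\end{proposition}

\begin{proof}
In $\fA(b)$, the $\rel{Mate}$-equations say that $Y_{(\sigma,a)}=1+a+s(\sigma)$ for some value $s(\sigma)\in\F_2$. The $\rel{Sum}$-equations then say that $s(e,j)=s(e,j-1)+s(\xi_j)$. The $\rel{Mark}$-equations say that $s(e,0)=0$, and that $s(e,l)=c$ unless $e$ is spare. So $\fA(b)\in Q$ if and only if the non-spare equations of $\cL(b)$ are solvable. For $b_0$, the zero assignment is a solution. For $b_1$, any solution would be zero by Lemma~\ref{lem:kernel}, but the zero assignment violates the linking equations over $z^*$.

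Now let $b\in\{b_0,b_1\}$, and let $\beta$ be an automorphism of $\fA(b)$. It fixes every $\preceq$-class setwise and preserves $\rel{Add}$. Hence it acts on the vectors as some $g\in G$. It also fixes the numerals and preserves labels and $\rel{Addr}$. So there are values $s(\sigma)\in\F_2$ with
\[
\beta(\sigma,a)=(g\sigma,\,a+s(g\sigma)).
\]
Let $f$ be the assignment that gives each bit $\xi$ the value $s(\xi)$. Preservation of $\rel{Mark}$ yields $s(e,0)=0$. Preservation of $\rel{Sum}$ then yields $s(e,j)=\ell_{(e,j)}(f)$ by induction on $j$. Preservation of the distinguished feet of the segments $(e,l)$ now means that $f$ satisfies all degree equations and that
\[
\sum_t\alpha_tf_t=b+gb=b_0+gb_0 .
\]
The right-hand side vanishes at all $x$ with $\pi x\notin\Delta$. By Lemma~\ref{lem:kernel}, $f=0$. Consequently $gb_0=b_0$, so $g=1$ by Lemma~\ref{lem:rhs}, and $\beta$ is the identity.
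\end{proof}

\section{Lower bounds from local isomorphisms}\label{sec:transfer}

This section gives a criterion for choiceless indistinguishability that makes no reference to automorphisms. It does not depend on the construction above.

\begin{definition}\label{def:system}
A \emph{local system} consists of the following data.
\begin{itemize}
\item A finite join-semilattice of \emph{regions} with a least element $\bot$, and a monotone \emph{weight} function with $\wt(\bot)=0$ and $\wt(R\vee S)\le\wt(R)+\wt(S)$.
\item For every region $R$, a finite groupoid $\Gamma_R$ with objects $0$ and $1$. We write $\Gamma_R(i,j)$ for its set of arrows from $i$ to $j$.
\item For all $R\le S$, a \emph{restriction} functor $\Gamma_S\to\Gamma_R$, $\gamma\mapsto\gamma|_R$, which is the identity on objects. We require $\gamma|_S=\gamma$, and $(\gamma|_{R})|_{R'}=\gamma|_{R'}$ for $R'\le R$.
\end{itemize}
The system has \emph{width $K$} if, for every $S$ with $\wt(S)\le K$, the set $\Gamma_S(0,1)$ is non-empty and all restriction maps $\Gamma_S(i,j)\to\Gamma_R(i,j)$ are surjective.

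A system of width $K$ has \emph{$(h,w)$-supports} if the following holds. For every $R$ with $\wt(R)\le K$ and every subgroup $H\le\Gamma_R(0,0)$ of index at most $2^h$, there is a region $R^*$ with $\wt(R^*)\le w$ such that
\[
\gamma\in\Gamma_{R\vee R^*}(0,0)\ \text{ and }\ \gamma|_{R^*}=1\quad\Longrightarrow\quad\gamma|_R\in H .
\]
\end{definition}

An \emph{action} of $\Gamma_R$ on a pair of sets $(X_0,X_1)$ assigns a bijection $X_i\to X_j$ to each arrow in $\Gamma_R(i,j)$, compatibly with composition. For $S\ge R$, the groupoid $\Gamma_S$ then acts by restriction.

\begin{definition}\label{def:local}
Fix a local system of width $K$. A pair $(\fB_0,\fB_1)$ of structures is \emph{$w$-local} if their universes can be partitioned into \emph{cells} $X_0^\lambda$ and $X_1^\lambda$, indexed by the same set of indices $\lambda$, such that:
\begin{enumerate}[(i)]
\item Each $\lambda$ is equipped with a region $R_\lambda$ of weight at most $w$ and an action of $\Gamma_{R_\lambda}$ on $(X_0^\lambda,X_1^\lambda)$. A region $R\ge R_\lambda$ is said to \emph{cover} the elements of these two cells.
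\item If $\wt(R)\le K$, then every $\gamma\in\Gamma_R(i,j)$ acts as an isomorphism between the substructures of $\fB_i$ and $\fB_j$ that consist of the elements covered by $R$.
\end{enumerate}
\end{definition}

The point of this notion is that it is inherited by every interpreted structure that is not too large.

\begin{theorem}\label{thm:transfer}
Consider a local system of width $K$ with $(h,w)$-supports. Suppose that $2qw\le K$ and that $(\fB_0,\fB_1)$ is $w$-local.
\begin{enumerate}[(a)]
\item The structures $\fB_0$ and $\fB_1$ have the same size and satisfy the same $\cC^q$-sentences.
\item If $I$ is a $\cC^q$-interpretation with $|I(\fB_0)|\le2^h$, then $(I(\fB_0),I(\fB_1))$ is $w$-local.
\end{enumerate}
\end{theorem}

We first show that, under these hypotheses, the arrows preserve formulas.

\begin{lemma}\label{lem:formulas}
Let $\varphi(\bar x)\in\cC^q$, let $\wt(R)\le K$ and $\gamma\in\Gamma_R(i,j)$, and let $\bar a$ be a tuple in $\fB_i$ that is covered by $R$. Then $\fB_i\models\varphi(\bar a)$ if and only if $\fB_j\models\varphi(\gamma\bar a)$.
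\end{lemma}

\begin{proof}
We use induction on $\varphi$. Atomic formulas are handled by condition (ii), and connectives are immediate. Let $\varphi=\exists^{\ge c}y\,\chi(\bar x,y)$, where $\bar x$ lists the free variables of $\varphi$. There are at most $q-1$ of them. Let $R_0\le R$ be the join of the regions of the entries of $\bar a$. For each $\lambda$ we have $\wt(R_0\vee R_\lambda)\le qw\le K$. So $\gamma|_{R_0}$ extends to an arrow $\gamma_\lambda\in\Gamma_{R_0\vee R_\lambda}(i,j)$, and $\gamma_\lambda\bar a=\gamma\bar a$. By induction, $\gamma_\lambda$ maps the witnesses of $\chi(\bar a,y)$ in $X_i^\lambda$ bijectively to the witnesses of $\chi(\gamma\bar a,y)$ in $X_j^\lambda$. Summing over $\lambda$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Corresponding cells have equal size because $\Gamma_{R_\lambda}(0,1)\ne\emptyset$. The rest of (a) is Lemma~\ref{lem:formulas} for an arrow in $\Gamma_\bot(0,1)$. For (b), let $I$ have dimension $d$. We proceed in three steps.

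\smallskip\noindent\emph{Step 1: actions on the new elements.}
For a tuple $\bar\lambda$ of $d$ cell indices, let $X_i^{\bar\lambda}$ be the product of the corresponding cells, and let $R_{\bar\lambda}$ be the join of their regions. Then $\wt(R_{\bar\lambda})\le dw$. Order the tuples $\bar\lambda$ arbitrarily. The \emph{profile} of an element $y$ of $I(\fB_i)$ is the first $\bar\lambda$ such that $y$ has a representative $\bar a\in X_i^{\bar\lambda}$. For $\gamma\in\Gamma_{R_{\bar\lambda}}(i,j)$, let $\gamma y$ be the class of $\gamma\bar a$. This is well defined by Lemma~\ref{lem:formulas}, applied to $\delta$ and $\varepsilon$.

Suppose that $y$ also has a representative in $X_i^{\bar\lambda'}$. Since $2dw\le K$, we can extend $\gamma$ to $R_{\bar\lambda}\vee R_{\bar\lambda'}$. Lemma~\ref{lem:formulas} for $\varepsilon$ then shows that $\gamma y$ has a representative in $X_j^{\bar\lambda'}$. The same argument applies to $\gamma^{-1}$, so $\gamma y$ has the same profile as $y$. Thus $\Gamma_{R_{\bar\lambda}}$ acts on the elements of profile $\bar\lambda$. The orbits of these actions are the new cells.

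\smallskip\noindent\emph{Step 2: shrinking the regions.}
Let $(Y_0,Y_1)$ be such an orbit, and write $R=R_{\bar\lambda}$. The set $Y_0$ is non-empty, has at most $2^h$ elements, and is permuted transitively by $\Gamma_R(0,0)$. Apply the support property to the stabiliser of some $y\in Y_0$ to obtain $R^*$. Put $S=R\vee R^*$, so $\wt(S)\le(d+1)w\le K$.

The kernel of $\Gamma_S(0,0)\to\Gamma_{R^*}(0,0)$ fixes $y$. It is normal in $\Gamma_S(0,0)$, and this group is transitive on $Y_0$ because it maps onto $\Gamma_R(0,0)$. Hence the kernel fixes $Y_0$ pointwise. Conjugation by an arrow in $\Gamma_S(0,1)$ gives the same statement for the object $1$ and the set $Y_1$. Therefore two arrows in $\Gamma_S(i,j)$ with the same restriction to $R^*$ act in the same way. Since restriction is surjective, the action of $\Gamma_S$ on $(Y_0,Y_1)$ descends to an action of $\Gamma_{R^*}$. We equip the new cell with the region $R^*$ and this action.

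\smallskip\noindent\emph{Step 3: the relations.}
Let $P$ be an $a$-ary symbol, and let $y_1,\dots,y_a$ be elements of $I(\fB_i)$. Denote their regions from Step~1 by $R_1,\dots,R_a$ and those from Step~2 by $R_1^*,\dots,R_a^*$. Let $\gamma$ be an arrow from $i$ to $j$ over a region that contains all $R_l^*$. Restrict $\gamma$ to $\bigvee_lR_l^*$, and extend the result to an arrow $\gamma'$ over $\bigvee_l(R_l^*\vee R_l)$. This is possible because that region has weight at most $aw+adw\le2qw\le K$.

Let $\bar a_l$ be a representative of $y_l$ in the cells given by its profile. By Step~2, $\gamma y_l$ is the class of $\gamma'\bar a_l$. By Lemma~\ref{lem:formulas} for $\varphi_P$ and $\gamma'$, the tuple $(y_1,\dots,y_a)$ is in $P$ if and only if $(\gamma y_1,\dots,\gamma y_a)$ is. This proves condition (ii).
\end{proof}

\section{Local isomorphisms of the multipedes}\label{sec:local}

Fix arbitrary $b^0,b^1\in\cP$. We define a local system for the pair $(\fA(b^0),\fA(b^1))$. A region is a tuple $R=(J_1,\dots,J_n)$ of subspaces of $Z$. Regions are ordered by componentwise inclusion, and the join is the componentwise sum. Put
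\[
\wt(R)=\sum_t\dim J_t,\qquad X_R=\pi^{-1}(J_1)\times\dots\times\pi^{-1}(J_n)\subseteq W^n .
\]
The set $X_R$ is $G$-invariant. We write $\cP|_R$ and $\cP_t|_R$ for the spaces of restrictions to $X_R$.

Let $\Gamma_R(i,j)$ be the set of all pairs $(g,f)$ with $g\in G$ and $f=(f_1,\dots,f_n)\in\prod_t\cP_t|_R$ such that
\begin{equation}\label{eq:arrow}
\sum_t\alpha_tf_t=b^j+gb^i\qquad\text{on }X_R .
\end{equation}
Composition is given by $(g',f')(g,f)=(g'g,\,f'+g'f)$, and the inverse of $(g,f)$ is $(g^{-1},g^{-1}f)$. The restriction functors keep $g$ and restrict $f$. This is a local system.

On a region of small weight, one of the total degree bounds has no effect.

\begin{lemma}\label{lem:free}
If $\wt(R)\le n^2$, then there is a $u\in[n]$ with $\cP_u|_R=\cP|_R$.
\end{lemma}

\begin{proof}
Choose $u$ with $\dim J_u\le n$. Take an adapted coordinate system in which $J_u$ is the common zero set of all but $\dim J_u$ of the $Z$-coordinates. From a function in $\cF$, delete all monomials that contain one of the coordinates vanishing on $J_u$. The result has degree at most $2n$, so it lies in $\cD$, and it has the same restriction to $\pi^{-1}(J_u)$. Apply this to the $u$-th tensor factor.
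\end{proof}

\begin{lemma}\label{lem:width}
The system has width $n^2$. Moreover, if $\wt(S)\le n^2$, then every $g\in G$ occurs in some arrow $(g,f)\in\Gamma_S(i,j)$.
\end{lemma}

\begin{proof}
Let $\wt(S)\le n^2$, and take $u$ from Lemma~\ref{lem:free} for $S$. Given any $g\in G$ and any $p_t\in\cP_t$ for $t\ne u$, the function
\[
p_u=\alpha_u^{-1}\Big(b^j+gb^i+\sum_{t\ne u}\alpha_tp_t\Big)
\]
lies in $\cP$. Its restriction to $X_S$ therefore lies in $\cP_u|_S$, and $(g,p|_{X_S})\in\Gamma_S(i,j)$. This shows that every $g$ occurs.

Now let $R\le S$ and $(g,f)\in\Gamma_R(i,j)$. For $t\ne u$, choose $p_t\in\cP_t$ extending $f_t$. By \eqref{eq:arrow}, $p_u$ then extends $f_u$. So $(g,f)$ is the restriction of an arrow over $S$.
\end{proof}

\begin{lemma}\label{lem:initial}
The pair $(\fA(b^0),\fA(b^1))$ is $(3n+1)$-local.
\end{lemma}

\begin{proof}
The cells are the $\preceq$-classes. Cells of vectors and numerals get the region $\bot$. An arrow $(g,f)$ acts on vectors as $g$ and fixes the numerals.

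For a foot of a segment $\sigma$, let $J_t$ be the span of all $\pi(w)$ such that $(t,w)$ occurs in the address of $\sigma$. The region $R=(J_1,\dots,J_n)$ depends only on the label and has weight at most $3n+1$. The form $\ell_\sigma$ involves only values at points of $X_R$. We can therefore define
\[
(g,f)(\sigma,a)=(g\sigma,\,a+\ell_{g\sigma}(f)).
\]
This is an action, since $\ell_{g'g\sigma}(g'f)=\ell_{g\sigma}(f)$.

Consider an arrow $(g,f)$ from $i$ to $j$ and the elements covered by its region. The arrow clearly preserves $\preceq$, $\rel{Add}$, $\rel{Addr}$ and $\rel{Mate}$. It preserves $\rel{Sum}$ because the forms of the three segments in a $\rel{Sum}$-triple add up to zero. It preserves the marks on the segments $(e,0)$ because their forms are zero. For the last segment of a degree equation, the form vanishes at $f$, since $f_t$ extends to a member of $\cP_t$. For the last segment of a linking equation at $x$, the distinguished foot carries one bit of $b^i(x)$. By \eqref{eq:arrow}, its image carries the corresponding bit of
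\[
b^i(x)+b^j(gx)+(gb^i)(gx)=b^j(gx).
\]
So $\rel{Mark}$ and $\rel{Spare}$ are preserved. The same holds for the inverse arrow, which gives condition (ii).
\end{proof}

\section{Supports for local isomorphisms}\label{sec:support}

It remains to prove the following support theorem.

\begin{theorem}\label{thm:support}
For every $0\le h\le n^3$, the local system of Section~\ref{sec:local} has $(h,1600h/n)$-supports.
\end{theorem}

We first treat a single copy of $W$, then the product $W^n$, and finally the groupoids.

\subsection{A single argument}

Fix an adapted coordinate system. Let $a$ be a $V$-coordinate with dual basis vector $v_a\in V$, and let $c\ne a$ be any other coordinate. The \emph{transvection} $T_{a,c}\in G_1$ is the involution $w\mapsto w+c(w)v_a$. It acts on functions by substituting $a+c$ for $a$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:transvections}
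Let $L\le G_1$ have index at most $2^\eta$, where $\eta\le n^2/40$. Then there is an adapted coordinate system in which at most $36\eta/n$ coordinates are declared \emph{bound} and the others \emph{free}, such that $T_{a,c}\in[L,L]$ for every free $V$-coordinate $a$ and every free coordinate $c\ne a$.
\end{lemma}

With these transvections, we can show that an invariant subspace of small codimension is defined by conditions on few fibres.

\begin{lemma}\label{lem:single}
Let $L\le G_1$ have index at most $2^\eta$. There is a subspace $J\le Z$ with $\dim J\le800\eta/n$ such that the following holds for both $E=\cF$ and $E=\cD$. Every $[L,L]$-invariant subspace $E'\le E$ of codimension at most $n^3$ contains all functions in $E$ that vanish on $\pi^{-1}(J)$.
\end{lemma}

\begin{proof}
If $\eta>n^2/40$, take $J=Z$. Otherwise apply Lemma~\ref{lem:transvections}. At most $0.9n\le n-3$ coordinates are bound. Let $J$ be the common zero set of the free $Z$-coordinates, so $\dim J\le36\eta/n$. A function that vanishes on $\pi^{-1}(J)$ is a sum of monomials each of which contains a free $Z$-coordinate. It thus suffices to show that $E'$ contains every monomial $\mu\in E$ in which some free coordinate occurs.

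\smallskip\noindent\textbf{Claim.} As a function, $\mu=c_1c_2c_3\nu$, where $c_1,c_2,c_3$ are free coordinates of $\mu$, not necessarily distinct, and $\nu$ is a monomial dividing $\mu$ with at most $n-3$ $V$-coordinates. If $E=\cD$, then $\nu$ has degree at most $2n-3$.

\smallskip\noindent\emph{Proof of claim.} If $\mu$ has one or two free coordinates, list them with repetitions and let $\nu$ be the bound part of $\mu$. This works because $c^2=c$ as a function. Otherwise, remove three free coordinates from $\mu$, taking $V$-coordinates first. The degree drops by three. Either three $V$-coordinates were removed, or all remaining $V$-coordinates are bound. In both cases at most $n-3$ of them remain. This proves the claim.

\smallskip
There are at least $5n+3$ free $V$-coordinates, and at most $n$ of them occur in $\mu$. Choose disjoint sets $I_1,I_2,I_3$, each consisting of $n+1$ free $V$-coordinates that do not occur in $\mu$. The $(n+1)^3$ monomials $a_1a_2a_3\nu$ with $a_l\in I_l$ are linearly independent, and by the claim they lie in $E$. As $E'$ has codimension at most $n^3$, it contains a non-empty sum $p$ of them. Let $a_1a_2a_3\nu$ be one of the summands.

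The operator $\partial_l=T_{a_l,c_l}-1$ preserves $E'$. It annihilates the monomials without $a_l$, and it replaces $a_l$ by $c_l$ in the others. None of $c_1,c_2,c_3$ lies in $I_1\cup I_2\cup I_3$. Hence $\partial_1\partial_2\partial_3p=c_1c_2c_3\nu=\mu$, and so $\mu\in E'$.
\end{proof}

\subsection{All arguments at once}

A subgroup of a direct product need not be a product. The following standard commutator argument compensates for this.

\begin{lemma}\label{lem:product}
Let $H\le G=G_1^n$ have index at most $2^h$. There are subgroups $L_1,\dots,L_n\le G_1$ with $\sum_t\log[G_1:L_t]\le2h$ and $[L_1,L_1]\times\dots\times[L_n,L_n]\le H$.
\end{lemma}

\begin{proof}
Let $H_t^+$ consist of the elements of $H$ that are trivial in all positions before $t$, and let $H_t^-$ consist of those that are trivial in all positions after $t$. Let $L_t^+$ and $L_t^-$ be their projections to position $t$. Each of the two chains of subgroups computes the order of $H$, so $|H|=\prod_t|L_t^+|=\prod_t|L_t^-|$. The groups $L_t=L_t^+\cap L_t^-$ therefore satisfy the index bound. A commutator of an element of $H_t^+$ with an element of $H_t^-$ is trivial outside position $t$. Thus $H$ contains $[L_t,L_t]$, placed in position $t$.
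\end{proof}

\begin{proposition}\label{prop:tensor}
Let $H\le G$ have index at most $2^h$. There is a region $R^*$ with $\wt(R^*)\le1600h/n$ such that the following holds for every $t\in[n]$. Every $H$-invariant subspace of $\cP_t$ of codimension at most $n^3$ contains all functions in $\cP_t$ that vanish on $X_{R^*}$.
\end{proposition}

\begin{proof}
Take $L_1,\dots,L_n$ from Lemma~\ref{lem:product}. Let $J_s$ be the subspace that Lemma~\ref{lem:single} provides for $L_s$ with $\eta=\log[G_1:L_s]$. Then $R^*=(J_1,\dots,J_n)$ has weight at most $800\cdot2h/n$.

Write $\cP_t=\F_4\otimes E_1\otimes\dots\otimes E_n$ with $E_s\in\{\cF,\cD\}$, and let $U\le\cP_t$ be $H$-invariant of codimension at most $n^3$. Let $E_s^0\le E_s$ be the space of functions that vanish on $\pi^{-1}(J_s)$. Fix $s$ and an element $y$ of the tensor product of all factors other than $E_s$. The space $\{p\in E_s\mid p\otimes y\in U\}$ is $[L_s,L_s]$-invariant and has codimension at most $n^3$. By Lemma~\ref{lem:single}, it contains $E_s^0$. As $y$ was arbitrary, $U$ contains
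\[
\F_4\otimes E_1\otimes\dots\otimes E_s^0\otimes\dots\otimes E_n
\]
for every $s$. Restriction to $X_{R^*}$ is the tensor product of the restriction maps of the factors. Its kernel is therefore the sum of these $n$ spaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $\wt(R)\le n^2$, and let $H\le\Gamma_R(0,0)$ have index at most $2^h$. By Lemma~\ref{lem:width}, the homomorphism $(g,f)\mapsto g$ maps $\Gamma_R(0,0)$ onto $G$. So the image $\bar H$ of $H$ has index at most $2^h$ in $G$. Let $R^*$ be the region that Proposition~\ref{prop:tensor} provides for $\bar H$. Put
\[
M=\{f\mid(1,f)\in\Gamma_R(0,0)\},\qquad M_H=\{f\mid(1,f)\in H\}.
\]
Then $M$ consists of the $f\in\prod_t\cP_t|_R$ with $\sum_t\alpha_tf_t=0$, and $M_H$ is a subspace of codimension at most $h\le n^3$. It is $\bar H$-invariant because $(g,f')(1,f)(g,f')^{-1}=(1,gf)$.

Take $u$ from Lemma~\ref{lem:free} for $R$. For $t\ne u$ and $p\in\cP_t$, let $\iota_t(p)$ be the tuple of functions on $X_R$ with entry $p$ at position $t$, entry $\alpha_u^{-1}\alpha_tp$ at position $u$, and $0$ elsewhere. By the choice of $u$, this tuple lies in $M$. The map $\iota_t\colon\cP_t\to M$ is linear and $G$-equivariant. Hence $\iota_t^{-1}(M_H)$ is $\bar H$-invariant and has codimension at most $n^3$. By Proposition~\ref{prop:tensor}, $\iota_t(p)\in M_H$ whenever $p$ vanishes on $X_{R^*}$.

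Now let $\gamma\in\Gamma_{R\vee R^*}(0,0)$ with $\gamma|_{R^*}=1$. Then $\gamma=(1,f)$, where $f$ vanishes on $X_{R^*}$. For $t\ne u$, extend $f_t$ to some $p_t\in\cP_t$. This function also vanishes on $X_{R^*}$. An element of $M$ is determined by its entries at the positions other than $u$. Thus
\[
f|_{X_R}=\sum_{t\ne u}\iota_t(p_t)\in M_H,
\]
which means that $\gamma|_R\in H$.
\end{proof}

\section{Proving the main theorem}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Let $b^0,b^1\in\cP$ be arbitrary, and put
\[
K=n^2,\qquad h=\frac{n^3}{3200q},\qquad w=\frac{n^2}{2q}.
\]
By Lemma~\ref{lem:width} and Theorem~\ref{thm:support}, our local system has width $K$ and $(h,w)$-supports. Since $q\le n/8$, we have $w\ge3n+1$. So $(\fA(b^0),\fA(b^1))$ is $w$-local by Lemma~\ref{lem:initial}. As $2qw=K$, Theorem~\ref{thm:transfer}(b) shows that the pair stays $w$-local after each interpretation in the sequence. Theorem~\ref{thm:transfer}(a) then applies to the final pair.

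Taking $\fA_0=\fA(b_0)$ and $\fA_1=\fA(b_1)$, the remaining assertions follow from Proposition~\ref{prop:rigid}.
\end{proof}

To pass to graphs, we use a standard encoding of $\fA=\fA(b)$. Take a vertex for each element, for each tuple of each relation, and for each position of such a tuple. Join every position to its tuple and to the element that occupies it. The resulting graph is bipartite, and it is connected because $\preceq$ is total. Its vertices are of finitely many kinds, namely elements, tuples of $P$, and $i$-th positions of tuples of $P$, for the symbols $P\in\tau$. Number the kinds by $1,2,\dots$. To each vertex $v$ of kind $c$, attach a new triangle $v,v',v''$ and a pendant path of length $c$ at $v''$. Call the result $\mathrm{Gr}(\fA)$.

The original vertices are those that lie in a triangle and have a neighbour in another triangle. So $\fA$ can be recovered from $\mathrm{Gr}(\fA)$ in polynomial time, and the two have isomorphic automorphism groups. Moreover, $\mathrm{Gr}$ is a fixed first-order interpretation.

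\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the class of graphs that encode a structure in $Q$. It is decidable in polynomial time, and it contains exactly one of the rigid graphs $\mathrm{Gr}(\fA(b_0))$ and $\mathrm{Gr}(\fA(b_1))$.

By Theorem~\ref{thm:pil}, any CPT-sentence is equivalent to a polynomial-time interpretation program. Fix $q$ such that this program and $\mathrm{Gr}$ can be written in $\cC^q$. The two graphs, and the size bound of the program on them, are in $2^{O(n^2)}$. For large $n$, this is below $2^{n^3/(3200q)}$. The proof of Theorem~\ref{thm:quant} applies to any two right-hand sides, in either order. Hence, as long as one of the two runs respects the size bound, the corresponding stages have equal size and agree on $\varphi_{\rm halt}$ and $\varphi_{\rm out}$. The runs therefore halt or abort at the same stage, with the same answer.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
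(a) With a definable order, CPT would express every polynomial-time property of rigid graphs by the Immerman-Vardi theorem. This contradicts Theorem~\ref{thm:main}.

(b) The structure $\fA(b_0)$ is rigid. The structure $\fA(0)$ is not, because $G$ acts on it by $(\sigma,a)\mapsto(g\sigma,a)$. The preceding proof applies to this pair as well.

(c) Let $\Gamma'$ and $\Gamma''$ be the local systems for the pairs of right-hand sides $(b_0,b_0)$ and $(b_0,b_1)$. Their product, with arrow sets $\Gamma'_R(i,j)\times\Gamma''_R(i,j)$, has width $n^2$. A subgroup of index at most $2^h$ in $\Gamma'_R(0,0)\times\Gamma''_R(0,0)$ meets each factor in a subgroup of index at most $2^h$. Applying Theorem~\ref{thm:support} to both intersections and joining the two regions shows that the product has $(h,3200h/n)$-supports for $h\le n^3$.

With respect to this product, the pair
\[
\big(\fA(b_0)\uplus\fA(b_0),\ \fA(b_0)\uplus\fA(b_1)\big)
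\]
is $(3n+1)$-local. The argument above, now with $h=n^3/(6400q)$, shows that no CPT-sentence distinguishes the graph encodings of these two structures for large $n$. Each of them is the disjoint union of two connected rigid graphs. The two components are isomorphic in the first case and non-isomorphic in the second.
\end{proof}

\section{Conclusion and future research}

The absence of automorphisms does not make choiceless computation as strong as ordinary computation. Our multipedes are rigid, yet every structure of polynomial size that a program builds from them inherits a rich system of local isomorphisms. Theorem~\ref{thm:transfer} isolates what such a system must satisfy, and it may be useful for other classes of inputs with few automorphisms.

The exponent $3/2$ cannot be improved with these instances. There are $2^{O(n^3)}$ ways to choose an ordered basis in each of the $n$ copies of $W$. Every such choice orders all vectors and segments, and leaves colour classes of size at most two. On structures of this kind, CPT captures \ptime\ \cite{AGGP}. So all choices can be processed in parallel at a total cost of $2^{O((\log N)^{3/2})}$. We leave open whether choiceless quasi-polynomial time suffices to order all rigid structures.

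A second question concerns linear algebra. Since our query is an equation system over $\F_2$, the result says nothing against CPT with rank operators. We do not know whether that logic captures \ptime\ on rigid structures.

\begin{thebibliography}{99}\small
\bibitem{AGGP} F.~Abu Zaid, E.~Gr\"adel, M.~Grohe and W.~Pakusa. Choiceless polynomial time on structures with small Abelian colour classes. In \emph{MFCS}, 2014.
\bibitem{BG} A.~Blass and Y.~Gurevich. Strong extension axioms and Shelah's zero-one law for choiceless polynomial time. \emph{J. Symb. Log.} 68, 2003.
\bibitem{BGS99} A.~Blass, Y.~Gurevich and S.~Shelah. Choiceless polynomial time. \emph{Ann. Pure Appl. Logic} 100, 1999.
\bibitem{BGS02} A.~Blass, Y.~Gurevich and S.~Shelah. On polynomial time computation over unordered structures. \emph{J. Symb. Log.} 67, 2002.
\bibitem{CFI} J.~Cai, M.~F\"urer and N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica} 12, 1992.
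\bibitem{CH} A.~Chandra and D.~Harel. Structure and complexity of relational queries. \emph{J. Comput. Syst. Sci.} 25, 1982.
\bibitem{DRR} A.~Dawar, D.~Richerby and B.~Rossman. Choiceless polynomial time, counting and the Cai-F\"urer-Immerman graphs. \emph{Ann. Pure Appl. Logic} 152, 2008.
\bibitem{Eva} D.~M. Evans. The small index property for infinite dimensional classical groups. \emph{J. Algebra} 136, 1991.
\bibitem{Fla} H.~Flanders. On spaces of linear transformations with bounded rank. \emph{J. London Math. Soc.} 37, 1962.
\bibitem{GKPS} E.~Gr\"adel, {\L}.~Kaiser, W.~Pakusa and S.~Schalth\"ofer. Characterising choiceless polynomial time with first-order interpretations. In \emph{LICS}, pages 677--688, 2015.
\bibitem{GSW} M.~Grohe, P.~Schweitzer and D.~Wiebking. Deep Weisfeiler Leman. In \emph{SODA}, 2021. arXiv:2003.10935.
\bibitem{Gur} Y.~Gurevich. Logic and the challenge of computer science. In \emph{Current Trends in Theoretical Computer Science}, 1988.
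\bibitem{GS} Y.~Gurevich and S.~Shelah. On finite rigid structures. \emph{J. Symb. Log.} 61, 1996.
\bibitem{Imm} N.~Immerman. Relational queries computable in polynomial time. \emph{Inf. Control} 68, 1986.
\bibitem{Lean} A Lean-verified proof that CPT+WSC+Rank is a proper subset of PTIME. arXiv:2612.21673, 2026.
\bibitem{LS} M.~Lichter and P.~Schweitzer. Choiceless polynomial time with witnessed symmetric choice. In \emph{LICS}, 2022. arXiv:2205.14003.
\bibitem{MS} F.~J. MacWilliams and N.~J.~A. Sloane. \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.
\bibitem{OAI1} OpenAI. Choiceless polynomial time with counting does not capture polynomial time. Preprint, \texttt{github.com/openai/math}, September 2026.
\bibitem{OAI2} OpenAI. Witnessed symmetric choice is strictly stronger than choiceless polynomial time with counting. Preprint, \texttt{github.com/openai/math}, September 2026.
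\bibitem{Pago} B.~Pago. Lower bounds for Choiceless Polynomial Time via symmetric XOR-circuits. arXiv:2302.05426, 2023.
\bibitem{Ros} B.~Rossman. Choiceless computation and symmetry. In \emph{Fields of Logic and Computation}, 2010.
\bibitem{She} S.~Shelah. Choiceless polynomial time logic: inability to express. In \emph{CSL}, 2000. arXiv:math/9807179.
\bibitem{Var} M.~Y. Vardi. The complexity of relational query languages. In \emph{STOC}, 1982.
\end{thebibliography}

\section{Appendix}

\subsection{Spaces of matrices of small rank}

Lemma~\ref{lem:transvections} is a finite counterpart of the small index property of linear groups \cite{Eva}. We give a direct proof. It uses the following compression lemma, which belongs to a line of results going back to Flanders \cite{Fla}.

\begin{lemma}\label{lem:compression}
Let $U,U'$ be finite-dimensional spaces, and let $\mathcal T\le\Hom(U,U')$ be a linear space of maps of rank at most $\rho$. There are subspaces $U_0\le U$ and $\Lambda\le(U')^*$, each of codimension at most $2\rho$, such that $\lambda(Tv)=0$ for all $T\in\mathcal T$, $v\in U_0$ and $\lambda\in\Lambda$.
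\end{lemma}

\begin{proof}
We may assume that $\rho$ is the maximum rank in $\mathcal T$, and we use induction on $\rho$. The case $\rho=0$ is trivial. Otherwise, take $T_0\in\mathcal T$ of rank $\rho$. Choose bases in which $T_0$ has the block form below, and write each $T\in\mathcal T$ accordingly:
\[
T_0=\begin{pmatrix}I_\rho&0\\0&0\end{pmatrix},\qquad
T=\begin{pmatrix}T_{11}&T_{12}\\T_{21}&T_{22}\end{pmatrix}.
\]
Let $\rho'=\rk T_{22}$, and choose an invertible $\rho'\times\rho'$ submatrix $D$ of $T_{22}$. Consider the submatrix $\left(\begin{smallmatrix}T_{11}&A\\A'&D\end{smallmatrix}\right)$ of $T$. Its rank is $\rho'+\rk S$, where $S=T_{11}-AD^{-1}A'$. The corresponding submatrix of $T+T_0$ has rank $\rho'+\rk(S+I_\rho)$. One of $S$ and $S+I_\rho$ has rank at least $\rho/2$. Since both $T$ and $T+T_0$ have rank at most $\rho$, it follows that $\rho'\le\rho/2$.

Passing to the blocks $T_{22}$ costs codimension $\rho$ on each side. The induction hypothesis for the space of these blocks costs at most a further $\rho$.
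\end{proof}

\subsection{Transvections in subgroups of small index}

\begin{proof}[Proof of Lemma~\ref{lem:transvections}]
Write $V=V_1\oplus V_2\oplus V_3$ with $\dim V_i=2n$. We extend linear maps and linear forms on summands of $W=V_1\oplus V_2\oplus V_3\oplus Z$ by zero on the other summands.

Let $\{i,j,k\}=\{1,2,3\}$. The sets $1+\Hom(V_k,V_i)$ and $1+\Hom(V_j\oplus Z,V_k)$ are subgroups of $G_1$, in which multiplication corresponds to addition of maps. Each of them meets $L$ in a subgroup of index at most $2^\eta$. Therefore
\[
\mathcal X=\{X\in\Hom(V_k,V_i)\mid1+X\in L\},\qquad
\mathcal Y=\{Y\in\Hom(V_j\oplus Z,V_k)\mid1+Y\in L\}
\]
are subspaces of codimension at most $\eta$. For $X\in\mathcal X$ and $Y\in\mathcal Y$ we have $X^2=Y^2=YX=0$, so the commutator of $1+X$ and $1+Y$ is $1+XY$. Let $\mathcal S\le\Hom(V_j\oplus Z,V_i)$ be the span of these products $XY$. Then $1+\mathcal S\subseteq[L,L]$.

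Let $\mathcal T\le\Hom(V_i,V_j\oplus Z)$ be the annihilator of $\mathcal S$ under the perfect pairing $(T,S)\mapsto\tr(TS)$. For $T\in\mathcal T$, consider the bilinear form $(X,Y)\mapsto\tr(TXY)$ on $\Hom(V_k,V_i)\times\Hom(V_j\oplus Z,V_k)$. Its rank equals that of the linear map $X\mapsto TX$, which is $2n\cdot\rk T$. The form vanishes on $\mathcal X\times\mathcal Y$, so its rank is at most $2\eta$. Hence $\rk T\le\eta/n$.

Lemma~\ref{lem:compression} now gives subspaces $U_{ij}\le V_i$ and $\Lambda_{ij}\le(V_j\oplus Z)^*$ of codimension at most $2\eta/n$. For $v\in U_{ij}$ and $\lambda\in\Lambda_{ij}$, the map $w\mapsto\lambda(w)v$ pairs with each $T\in\mathcal T$ to $\lambda(Tv)=0$. It therefore belongs to $\mathcal S$, and so
\begin{equation}\label{eq:transvection}
\big(w\mapsto w+\lambda(w)v\big)\in[L,L].
\end{equation}

We do this for all six ordered pairs $(i,j)$, and put
\[
U_i=\bigcap_{j\ne i}U_{ij},\qquad
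\Lambda_j=V_j^*\cap\bigcap_{i\ne j}\Lambda_{ij},\qquad
\Lambda_Z=Z^*\cap\bigcap_{i\ne j}\Lambda_{ij},
\]
where the last intersection ranges over all six pairs. The codimensions of these spaces in $V_i$, $V_j^*$ and $Z^*$ are at most $4\eta/n$, $4\eta/n$ and $12\eta/n$, respectively.

The natural pairing between $U_i$ and $\Lambda_i$ has rank $r\ge2n-8\eta/n>0$. Choose $v_1,\dots,v_r\in U_i$ and $a_1,\dots,a_r\in\Lambda_i$ that are dual to each other. Extend $v_1,\dots,v_r$ to a basis of $V_i$ by a basis of the common kernel of $a_1,\dots,a_r$ in $V_i$. The dual basis of $V_i^*$ contains $a_1,\dots,a_r$. We declare these coordinates free and the others bound. For $Z$, take a basis of $\Lambda_Z$ as the free coordinates, and complete it to a basis of $Z^*$ by bound ones. In total, at most $3\cdot8\eta/n+12\eta/n=36\eta/n$ coordinates are bound.

Let $a\in V_i^*$ and $c\ne a$ be free. If $c\notin V_i^*$, then $T_{a,c}\in[L,L]$ by \eqref{eq:transvection}. If $c\in V_i^*$, choose a free coordinate $c'\in V_j^*$ with $j\ne i$. Then $T_{a,c}$ is the commutator of $T_{a,c'}$ and $T_{c',c}$, both of which lie in $[L,L]$ by the first case.
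\end{proof}

\end{document}
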